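# A general ansatz for wave and Schrödinger equations with singular multiplicative noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a local solution theory for nonlinear wave and Schrödinger systems in which a singular random medium multiplies arbitrary smooth functions of the unknown. It covers Hamiltonian systems with time-independent noise, in every dimension and in the full subcritical regime. The counterterms are those of the parabolic theory. The main tool is an ansatz $u=U(x,v)$, where $U$ is built from the parabolic solutions started from constants. It absorbs all singular products and turns the renormalised energy into a classical energy with Hölder coefficients. We deduce that the renormalised solutions converge for a dense set of initial data. For the scalar wave equation with bounded coefficients, we also obtain global weak solutions from all data of finite energy, with weak-strong uniqueness.

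**Contents.** 1 Introduction. 2 Notations and prerequisites. 3 Renormalised equations. 4 Stochastic data. 5 The ansatz. 6 Estimates for the transformed equation. 7 A fixed point argument for the initial data. 8 Convergence of the renormalised solutions. 9 Global weak solutions. A Symbolic index.

## 1 Introduction

Local well-posedness of parabolic singular SPDEs is known in the whole subcritical regime. It follows from the theory of Regularity Structures [Hai14, BHZ19, CH16, BCCH21], and Bruned and Moench [BM26] recently derived it from a general ansatz in the paracontrolled calculus of [GIP15]. For scalar equations, global results are now available as well [ES26, SS26]. All of this rests on the smoothing effect of the heat kernel. It is pointed out in [BM26] that dispersive equations are therefore left out, and the hope is expressed there that the ansatz and its renormalisation can be carried over to them.

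We carry them over for Hamiltonian equations in a time-independent random medium. These take the form

$$
\mathscr D u=\Delta u+\nabla W_0(u)+\sum_{\ell=1}^{\ell_0}\nabla W_\ell(u)\,\xi_\ell(x),\qquad (t,x)\in\mathbf R\times\mathbf T^d. \tag{1.1}
$$

Here $u$ takes values in $\mathbf R^n$ and the $W_\ell:\mathbf R^n\to\mathbf R$ are arbitrary smooth functions. In the *wave case*, $\mathscr D=\partial_t^2$. In the *Schrödinger case*, $\mathscr D=J\partial_t$, where $J$ is multiplication by $\pm i$ on $\mathbf R^n=\mathbf C^{n/2}$. The noises belong to $C^{\alpha-2}(\mathbf T^d)$ with $\alpha\in(0,1)$. The subcriticality condition is $\alpha>0$, and the number of counterterms tends to infinity as $\alpha\to0$.

To our knowledge, (1.1) has so far been solved in the singular regime only when the noise acts as a linear potential $u\xi$. In that case one first constructs the Anderson Hamiltonian $\Delta+\xi$ [AC15, Lab19], which can be done in the full subcritical regime [MvZ22, FMM26]. The remaining nonlinearity is then treated as a perturbation [DW18, GUZ20, TV23, MZ24]. When $\nabla W_\ell$ is nonlinear, the singular part of the linearised operator depends on the solution, so there is no fixed operator to perturb. Nor do the wave and Schrödinger propagators supply the two derivatives needed to define the product. The methods of [GKO24, DNY22, BDNY24] concern additive noise or random data with polynomial nonlinearities, and do not address this difficulty.

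Let $\xi_\ell^\varepsilon$ be a mollification of $\xi_\ell$. Our only hypothesis on the noise is Assumption 1 in Section 2.2: its law is stationary and even, and its BPHZ models converge. This covers white noise in dimensions two and three, and Gaussian noises of any regularity above $-2$ in dimensions $d\ge4$. We fix a sequence $\varepsilon\to0$ and a realisation along which the models converge to a limit $Z$. The renormalised potential is

$$
\mathcal W_\varepsilon(x,u)=W_0(u)+\sum_{\ell=1}^{\ell_0}W_\ell(u)\xi^\varepsilon_\ell(x)+\sum_{\mathfrak t}\frac{c_\varepsilon(\mathfrak t)}{|\mathrm{Aut}\,\mathfrak t|}\,W[\mathfrak t](u). \tag{1.2}
$$

The last sum runs over finitely many unrooted trees, and the $c_\varepsilon(\mathfrak t)$ are the BPHZ constants of the parabolic theory (see Section 3). The renormalised equation is

$$
\mathscr D u^\varepsilon=\Delta u^\varepsilon+\nabla\mathcal W_\varepsilon(x,u^\varepsilon), \tag{1.3}
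$$

where $\nabla\mathcal W_\varepsilon$ is the gradient in $u$. By *data* we mean $u(0)$ in the Schrödinger case and $(u(0),\partial_tu(0))$ in the wave case. A family of smooth data is *prepared* if it converges uniformly and if the time derivatives computed from (1.3) satisfy

$$
\sup_\varepsilon\|\partial_t^ju^\varepsilon(0)\|_{L^\infty}<\infty,\qquad j\le 4d+10.
$$

This is the nonlinear analogue of taking data in the domain of a power of the Anderson Hamiltonian. We set $\eta=\alpha/2$ and state the main theorem.

**Theorem 1.1.** *Under Assumption 1, the following holds in both the wave and the Schrödinger cases.*

1. *Limits of prepared data are dense among continuous data, for the uniform norm.*
2. *For any prepared data, there exist $T_-<0<T_+$ and a function $u$ with the following property. On every compact interval $I\subset(T_-,T_+)$, the solutions $u^\varepsilon$ of (1.3) exist for small $\varepsilon$ and converge to $u$ in $C^{2d+7}(I;C^\eta(\mathbf T^d))$.*
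3. *If $T_+<\infty$, then $\sum_{j\le 2d+7}\|\partial_t^ju(t)\|_{C^\eta}$ is unbounded as $t\uparrow T_+$. The same holds at $T_-$.*
4. *The limit $u$ depends only on $Z$ and on the limit of the data. In particular, it does not depend on the mollifier.*

The proof rests on a second result, which says that the whole renormalisation can be absorbed by a pointwise change of unknown. We write

$$
\mathcal E_\varepsilon(u)=\int_{\mathbf T^d}\tfrac12|\nabla u|^2-\mathcal W_\varepsilon(x,u)\,dx .
$$

**Theorem 1.2.** *Let $R,\delta>0$ and $m\in\mathbf N$. Under Assumption 1, there exist constants $e_\varepsilon$ and smooth functions $U_\varepsilon,A_\varepsilon,b_\varepsilon,V_\varepsilon$ of $x\in\mathbf T^d$ and $\lambda\in\mathbf R^n$, $|\lambda|\le R$, such that*

$$
\mathcal E_\varepsilon\big(U_\varepsilon(\cdot,v)\big)=e_\varepsilon+\int_{\mathbf T^d}\tfrac12A_\varepsilon(x,v)\nabla v\cdot\nabla v+b_\varepsilon(x,v)\cdot\nabla v+V_\varepsilon(x,v)\,dx \tag{1.4}
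$$

*for every smooth $v$ with $|v|\le R$. The matrix $A_\varepsilon$ is symmetric, and $U_\varepsilon-\lambda$, $\partial_\lambda U_\varepsilon-I$ and $A_\varepsilon-I$ are bounded by $\delta$. The four functions and their $\lambda$-derivatives of order at most $m$ converge in $C^\eta(\mathbf T^d)$, uniformly in $\lambda$.*

The argument has four steps.

- **Stochastic data.** We run the *parabolic* equation for a short time from each constant $\lambda$, and call the result $U_\varepsilon(\cdot,\lambda)$. It solves the singular elliptic equation up to a Hölder error (Proposition 4.1). Regularity Structures are used only here.
- **Ansatz.** We write $u=U_\varepsilon(x,v)$. The divergent terms of the energy then form a null Lagrangian, which gives (1.4).
- **Regularity in time.** The coefficients in (1.4) cannot be differentiated in $x$, but the equation can be differentiated in $t$. Energy estimates control the time derivatives, and elliptic estimates convert them into $C^{1+\eta}$ bounds. The Schrödinger case needs an additional estimate (Lemma 6.1).
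- **Data.** Prepared data are obtained by a fixed point argument on Taylor coefficients in time.

We illustrate the ansatz on the scalar wave equation, which is the hyperbolic version of gPAM. Dropping $\varepsilon$, suppose that $\Delta_xU+\nabla\mathcal W(x,U)=h(x,\lambda)$. For $u=U(x,v)$ one has

$$
\Delta u+\nabla\mathcal W(x,u)=h+\partial_\lambda U\,\Delta v+2\nabla_x\partial_\lambda U\cdot\nabla v+\partial_\lambda^2U\,|\nabla v|^2 .
$$

Multiplying by $\partial_\lambda U$ and setting $a=(\partial_\lambda U)^2$ turns (1.3) into

$$
\partial_t\big(a(x,v)\partial_tv\big)-\nabla\cdot\big(a(x,v)\nabla v\big)=\tfrac12\partial_\lambda a(x,v)\big(|\partial_tv|^2-|\nabla v|^2\big)+(h\,\partial_\lambda U)(x,v). \tag{1.5}
$$

The noise and the counterterms have disappeared, whatever the value of $\alpha$. Equation (1.5) makes sense in the energy space, and this leads to a global result.

**Theorem 1.3.** *Consider the wave case with $n=1$. Suppose that Assumption 1 holds and that $W_0',\dots,W_{\ell_0}'$ are bounded together with all their derivatives. Then $U_\varepsilon$ can be defined for all $\lambda\in\mathbf R$, and we denote its limit by $U$. For $(v_0,v_1)\in H^1\times L^2$, let $u^\varepsilon$ be the global finite-energy solution of (1.3) with data $(U_\varepsilon(\cdot,v_0),\partial_\lambda U_\varepsilon(\cdot,v_0)v_1)$.*

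1. *The family $(u^\varepsilon)$ is precompact in $C_{\rm loc}(\mathbf R;L^2)$. Every limit point is of the form $U(x,v)$, where $v$ is a global weak solution of the limiting equation (1.5) whose energy never exceeds its initial value.*
2. *If $(U(\cdot,v_0),\partial_\lambda U(\cdot,v_0)v_1)$ is a limit of prepared data, then for every such weak solution, $U(x,v)$ coincides on $(T_-,T_+)$ with the solution of Theorem 1.1.*

For instance, for white noise on $\mathbf T^2$, Theorem 1.1 applies to

$$
\partial_t^2u=\Delta u+\sin(u)\,\xi^\varepsilon-C_\varepsilon\sin(u)\cos(u),\qquad i\partial_tu+\Delta u=|u|^2u\,\xi^\varepsilon+3C_\varepsilon|u|^4u,
$$

with $C_\varepsilon\sim\frac1{2\pi}|\log\varepsilon|$. On $\mathbf T^3$ it applies with additional counterterms of fourth order in the noise. Theorem 1.3 applies to the first equation in both dimensions.

**Remark 1.4.** We do not treat space-time noise, so the question raised in [BM26] remains open in that setting. There the same change of unknown gives coefficients that are only Hölder continuous in time, and wave equations of this kind are in general ill-posed in Sobolev spaces [CDS79]. We also do not prove uniqueness for arbitrary data of finite energy. The numbers of time derivatives in Theorem 1.1 are not optimised.

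**Remark 1.5.** Several ingredients have a history.

- For a linear potential, the ansatz is a ground state transform, close to the exponential transform of [HL15, DW18]. Its nonlinear form combines the flow transformation of Doss and Sussmann [Dos77, Sus78] with the fields of extremals of Weierstrass [GH96].
- Energy estimates on time derivatives go back to [Kat85, DH85], and the preparation of the data to Kreiss [Kre80].
- Lemma 6.1 is in the spirit of the half-derivative estimates of [Kap66].
- The passage to unrooted trees is classical for Hamiltonian B-series [SA91].
- The proof of weak-strong uniqueness adapts the relative energy method of [Str99].

Section 2 recalls the parabolic theory, and Section 3 shows that its counterterms derive from the potential (1.2). Section 4 constructs the stochastic data, from which Theorem 1.2 is deduced in Section 5. Sections 6 to 8 prove Theorem 1.1, and Section 9 proves Theorem 1.3.

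## 2 Notations and prerequisites

### 2.1 Analytical setting

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and the scalar product of $L^2(\mathbf T^d;\mathbf R^n)$. A dot denotes $\partial_t$, and $C^r$ denotes the Hölder–Besov scale. The parabolic time is called $s$, and Hölder norms in $(s,x)$ are parabolic. Repeated indices are summed.

Let $A\in C^\eta$ satisfy $|A-I|\le1/2$, and suppose that $-\nabla\cdot(A\nabla z)=\nabla\cdot G+H$. We use the classical estimates for elliptic systems [GM12, Chapters 5 and 7]:

$$
\|z\|_{W^{1,p'}}\le C\big(\|G\|_{L^{p'}}+\|H\|_{L^p}+\|z\|_{L^p}\big)\quad\text{for }2\le p<p'<\infty,\ \ \tfrac1p-\tfrac1{p'}=\tfrac1{2d}, \tag{2.1}
$$

$$
\|z\|_{C^{1+\eta}}\le C\big(\|G\|_{C^\eta}+\|H\|_{L^{2d}}+\|z\|_{L^\infty}\big). \tag{2.2}
$$

The constants depend on $A$ only through $\|A\|_{C^\eta}$. We also use the interior version of (2.2) on balls.

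For fixed $\varepsilon$, (1.3) is semilinear with smooth coefficients. Smooth data therefore give a smooth solution, which continues as long as it stays bounded.

### 2.2 Decorated trees and the BPHZ constants

We use the regularity structure of [BHZ19] associated with parabolic systems of the form

$$
\partial_su=\Delta u+F_0(u)+\sum_{\ell=1}^{\ell_0}F_\ell(u)\xi_\ell+G_i(u)\partial_iu . \tag{2.3}
$$

A node of a tree either carries one noise and undifferentiated outgoing edges, or carries no noise and at most one outgoing edge with one spatial derivative. Nodes may also carry monomials. Noises have degree $\alpha-2$, and we take $\alpha$ irrational.

Give weight $\alpha$ to a node with a noise, $1$ to a node with a differentiated edge, and $2$ to any other node. Give each monomial its parabolic degree as weight. The degree of a tree is then its total weight minus $2$. We call a tree *plain* if all its nodes carry a noise and it has no monomial.

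Edges stand for a truncation $K$ of the heat kernel, even in $x$. Since the noise does not depend on time, they act on time-independent functions through the even kernel $\bar K=\int K(s,\cdot)\,ds$.

Let $\boldsymbol\Pi^\varepsilon$ be the canonical lift of $\xi^\varepsilon$, and let $\Delta^-$ be the extraction-contraction coaction. The BPHZ character $c_\varepsilon$ is the unique character such that

$$
\mathbb E\big[\big((c_\varepsilon\otimes\boldsymbol\Pi^\varepsilon)\Delta^-\tau\big)(0)\big]=0 \tag{2.4}
$$

for all trees $\tau$ of negative degree [BHZ19, Theorem 6.18]. We denote by $Z^\varepsilon$ the corresponding model, restricted to the trees needed to expand solutions up to a fixed order $\gamma\in(2-\alpha,2)$.

**Assumption 1.** *The noise $\xi=(\xi_\ell)$ is centred and stationary, and its law is invariant under $x\mapsto-x$. The mollifier is even, and $\xi^\varepsilon$ and its derivatives have moments of all orders. The models $Z^\varepsilon$ converge in probability to a model $Z$ which does not depend on the mollifier.*

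Since $\gamma<2$, no monomial in time occurs, and $Z^\varepsilon$ is the purely spatial model built from $\bar K$. For Gaussian noise of regularity above $\alpha-2$, its convergence follows from [CH16, HS24] when $2\alpha-2>-d/2$. This includes the covariances $(1-\Delta)^{-r}$ with $r\ge0$ and $r>d/2-2$. Convergence in probability gives almost sure convergence along a subsequence, which is the setting fixed in the introduction.

### 2.3 The parabolic theory

Let $S(\tau)$ be the symmetry factor of $\tau$ and $\Upsilon_F[\tau]$ its elementary differential. For a plain tree with noise $\ell$ at the root and branches $\tau_1,\dots,\tau_r$,

$$
\Upsilon_F[\tau]=D^rF_\ell\big(\Upsilon_F[\tau_1],\dots,\Upsilon_F[\tau_r]\big).
$$

The renormalised version of (2.3) is obtained by replacing $\xi$ with $\xi^\varepsilon$ and adding $\sum_\tau c_\varepsilon(\tau)\Upsilon_F[\tau]/S(\tau)$, where the sum runs over trees of negative degree. We write $\Psi^\varepsilon\phi$ for its classical solution with initial value $\phi$, and set

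$$
\|u\|_{\mathcal X}=\|u\|_{C^\eta([0,s_0]\times\mathbf T^d)}+\sup_{0<s<s_0}s^{\eta/2}\|u\|_{C^\alpha([s,s_0]\times\mathbf T^d)} .
$$

**Theorem 2.1** ([Hai14, Theorem 7.8], [BCCH21, Section 5]). *Consider a system (2.3) with smooth coefficients and any number of components, and let $R>0$. There exist $s_0,C>0$ such that, for $\|\phi\|_{C^\eta},\|\phi'\|_{C^\eta}\le R$, the solutions exist on $[0,s_0]$ and satisfy*

$$
\|\Psi^\varepsilon\phi\|_{\mathcal X}\le C,\qquad \|\Psi^\varepsilon\phi-\Psi^{\varepsilon'}\phi'\|_{\mathcal X}\le C\big(\|\phi-\phi'\|_{C^\eta}+\operatorname{dist}(Z^\varepsilon,Z^{\varepsilon'})\big). \tag{2.5}
$$

*A component whose equation contains no noise is also bounded in $C^{1+\alpha}(\mathbf T^d)$ at each positive time, uniformly in $\varepsilon$ and $\phi$. The constants depend only on $R$, on a bound for the models, and on finitely many derivatives of the coefficients on a bounded set.*

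The bounds (2.5) come from the fixed point in $\mathcal D^{\gamma,\eta}$, projected on its function component. For a component without noise, the right hand side takes values in a sector of regularity $\alpha-1$. Its reconstruction is thus bounded in $C^{\alpha-1}$, and the Schauder estimate gives the $C^{1+\alpha}$ bound. This theorem is the only result on singular SPDEs that our proofs use.

## 3 Renormalised equations

Let $\mathfrak t$ be an unrooted tree whose nodes are labelled by noises. Place the tensor $D^rW_\ell(u)$ at each node with label $\ell$ and $r$ neighbours, and contract the indices along the edges. We call the resulting scalar $W[\mathfrak t](u)$. The sum in (1.2) runs over such trees with fewer than $2/\alpha$ nodes.

**Proposition 3.1.** *The constant $c_\varepsilon(\tau)$ vanishes unless $\tau$ is plain, and it then depends only on the underlying unrooted tree. If $F_\ell=\nabla W_\ell$ for $0\le\ell\le\ell_0$ and $G=0$, the renormalised version of (2.3) is*

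$$
\partial_su=\Delta u+\nabla\mathcal W_\varepsilon(x,u). \tag{3.1}
$$

*Proof.* A tree of negative degree has total weight below $2$. It is therefore either plain, or it has exactly one derivative or one linear monomial in space. In the second case we call it odd.

Under $x\mapsto-x$, each spatial derivative and each factor $X_i$ changes sign. This sign is multiplicative under $\Delta^-$. As the law of $\xi^\varepsilon$ is even, changing the sign of $c_\varepsilon$ on odd trees gives another solution of (2.4). By uniqueness, $c_\varepsilon$ vanishes on odd trees.

For a plain tree $\tau$, only plain subtrees can then be extracted, and (2.4) becomes

$$
\sum_{\mathcal A}\ \prod_{\sigma\in\mathcal A}c_\varepsilon(\sigma)\ \mathbb E\big[(\boldsymbol\Pi^\varepsilon(\tau/\mathcal A))(0)\big]=0 .
$$

Here $\mathcal A$ runs over families of disjoint subtrees of $\tau$, and $\tau/\mathcal A$ is obtained by contracting each of them to a node without noise. The expectation is the integral of a product of kernels $\bar K$ and of a moment of $\xi^\varepsilon$, over the positions of all nodes but the root. The integrand is translation invariant and $\bar K$ is even, so the integral does not depend on the choice of the root. The term $\mathcal A=\{\tau\}$ equals $c_\varepsilon(\tau)$, and the other terms involve smaller trees. By induction, $c_\varepsilon(\tau)$ does not depend on the root.

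Finally, the Leibniz rule shows that $\nabla W[\mathfrak t]$ is the sum of $\Upsilon_F[\tau]$ over all choices of a root in $\mathfrak t$. A given rooted tree $\tau$ arises from $|\mathrm{Aut}\,\mathfrak t|/S(\tau)$ such choices. This gives (3.1). ∎

## 4 Stochastic data

Let $\Psi^\varepsilon\lambda$ be the solution of (3.1) started from the constant $\lambda\in\mathbf R^n$. We write $\partial_\mu=\partial/\partial\lambda_\mu$, and reserve the indices $i,j$ for spatial derivatives in this section and the next. For $s>0$, set

$$
U_\varepsilon(x,\lambda)=(\Psi^\varepsilon\lambda)(s,x),\qquad h_\varepsilon(x,\lambda)=\partial_s(\Psi^\varepsilon\lambda)(s,x),\qquad \theta^\varepsilon_{i\mu}=\partial_iU_\varepsilon\cdot\partial_\mu U_\varepsilon .
$$

By construction,

$$
\Delta_xU_\varepsilon+\nabla\mathcal W_\varepsilon(x,U_\varepsilon)=h_\varepsilon . \tag{4.1}
$$

The product $\theta^\varepsilon$ is singular when $\alpha\le1/2$. It is needed only for systems.

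**Proposition 4.1.** *Let $R,\delta>0$ and $m\in\mathbf N$. For all small $s>0$, the following holds uniformly in $|\lambda|\le R$ and $|\beta|\le m$.*

1. *One has $|U_\varepsilon-\lambda|+|\partial_\lambda U_\varepsilon-I|\le\delta$.*
2. *The functions $\partial_\lambda^\beta U_\varepsilon$ and $\partial_\lambda^\beta h_\varepsilon$ are bounded in $C^\alpha$ and converge in $C^\eta$.*
3. *The functions $\partial_\lambda^\beta\theta^\varepsilon$ are bounded in $C^{\alpha-1}$ and converge in $C^{\eta-1}$.*

*The limits depend only on $Z$ and $s$. If all the $\nabla W_\ell$ are bounded together with their derivatives, one can take $R=\infty$.*

*Proof.* We first embed all these quantities into one system of the form (2.3). For a vector field $F$, let $TF(u,w)=(F(u),DF(u)w)$ be its tangent lift. The chain rule and an induction on $\tau$ give $\Upsilon_{TF}[\tau]=T\Upsilon_F[\tau]$ for plain trees. By Proposition 3.1, differentiating in $\lambda$ therefore commutes with renormalisation.

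To the equations for $u=\Psi^\varepsilon\lambda$ and $\partial_\mu u$, we add

$$
\partial_sY_{i\mu}=\Delta Y_{i\mu}+\partial_iu\cdot\partial_\mu u,\qquad Y_{i\mu}(0)=0 .
$$

These equations receive no counterterm, because only plain trees contribute and the equation for $Y$ contains no noise. They do not affect the other components. Differentiating $m$ more times in $\lambda$, we obtain a renormalised system of the form (2.3) with constant initial values. We call its solution $\mathbf u_\varepsilon$.

By Theorem 2.1, $\mathbf u_\varepsilon$ is bounded and converges in $\mathcal X$. Its Hölder continuity at $s=0$ gives item 1 for small $s$. We also obtain item 2 for $U_\varepsilon$.

We next bound $w=\partial_s\mathbf u_\varepsilon$. The system is autonomous, so we may apply (2.5) to the initial values $\mathbf u_\varepsilon(s/4)$ and $\mathbf u_\varepsilon(s/4+r)$, divide by $r$, and let $r\to0$. With $Q_s=[s/2,s]\times\mathbf T^d$, this gives, for all $s$ below some $s_1>0$ independent of $\varepsilon$,

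$$
\|w\|_{C^\alpha(Q_s)}\le Cs^{-\eta/2}\|w(s/4)\|_{C^\eta}. \tag{4.2}
$$

On the other hand, compare $w$ with its backward space-time mollification at a scale $\varrho\le\sqrt s/2$, and move the time derivative onto the mollifier. This yields

$$
\|w(s)\|_{C^\eta}\le C\varrho^{\eta}\|w\|_{C^\alpha(Q_s)}+C\varrho^{-2-\eta}\|\mathbf u_\varepsilon\|_{L^\infty(Q_s)} . \tag{4.3}
$$

Taking $\varrho=\kappa\sqrt s$, we get

$$
\|w(s)\|_{C^\eta}\le C\kappa^\eta\|w(s/4)\|_{C^\eta}+C_\kappa s^{-2}.
$$

For fixed $\varepsilon$ the solution is smooth, so $\sup_{s\le s_1}s^2\|w(s)\|_{C^\eta}$ is finite. Choosing $\kappa$ with $16C\kappa^\eta\le1/2$ bounds this supremum uniformly in $\varepsilon$. By (4.2), $w$ is then bounded in $C^\alpha(Q_s)$. Applying (4.3) to $\mathbf u_\varepsilon-\mathbf u_{\varepsilon'}$ shows that $w(s)$ converges in $C^\eta$. This proves item 2 for $h_\varepsilon$.

For item 3, we write $\theta^\varepsilon=\partial_sY-\Delta Y$. The first term has just been controlled. The components $\partial_\lambda^\beta Y(s)$ are bounded in $C^{1+\alpha}$ by Theorem 2.1 and converge uniformly, so they converge in $C^{1+\eta}$.

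If the $\nabla W_\ell$ and their derivatives are bounded, we apply the argument to $u-\lambda$. Its equation has coefficients $\nabla W_\ell(\lambda+\cdot)$, whose bounds do not depend on $\lambda$. ∎

## 5 The ansatz

*Proof of Theorem 1.2.* We apply Proposition 4.1 with $m+1$ and $\delta/4$, assuming $\delta\le1$, and drop $\varepsilon$ from the notation. Set

$$
M_{\mu\nu}=\partial_\mu U\cdot\partial_\nu U,\qquad e=\tfrac12|\nabla_xU|^2-\mathcal W(x,U).
$$

For $u=U(x,v)$, the chain rule gives

$$
\mathcal E(u)=\int\tfrac12M_{\mu\nu}\,\partial_iv^\mu\partial_iv^\nu+\theta_{i\mu}\,\partial_iv^\mu+e\ dx, \tag{5.1}
$$

where all coefficients are evaluated at $(x,v(x))$. The function $e$ need not converge, but (4.1) gives the identity

$$
\partial_\mu e=\partial_iU\cdot\partial_i\partial_\mu U-\nabla\mathcal W\cdot\partial_\mu U=\partial_i\theta_{i\mu}-h\cdot\partial_\mu U . \tag{5.2}
$$

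Let $P$ be a smooth Fourier cut-off in $x$ to frequencies of order at most $N$, and let $\mathcal R=\Delta^{-1}(1-P)$. These operators act at fixed $\lambda$. Define

$$
\omega_{ji\mu}=\mathcal R(\partial_j\theta_{i\mu}-\partial_i\theta_{j\mu}),\qquad b_{i\mu}=P\theta_{i\mu}+\partial_i\mathcal R(h\cdot\partial_\mu U).
$$

Since $(1-P)\theta_{i\mu}=\partial_i\mathcal R\partial_j\theta_{j\mu}+\partial_j\omega_{ji\mu}$, identity (5.2) gives

$$
\theta_{i\mu}=b_{i\mu}+\partial_i\partial_\mu\mathcal Re+\partial_j\omega_{ji\mu}.
$$

We integrate the last two terms by parts against $\partial_iv^\mu$. The divergence of $x\mapsto(\nabla_x\mathcal Re)(x,v(x))$ has integral zero, so

$$
\int(\partial_i\partial_\mu\mathcal Re)(x,v)\,\partial_iv^\mu\,dx=-\int\big((1-P)e\big)(x,v)\,dx .
$$

As $\omega_{ji\mu}$ is antisymmetric in $(i,j)$, the term containing $\partial_i\partial_jv$ vanishes, and

$$
\int(\partial_j\omega_{ji\mu})(x,v)\,\partial_iv^\mu\,dx=-\int(\partial_\nu\omega_{ji\mu})(x,v)\,\partial_iv^\mu\partial_jv^\nu\,dx .
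$$

Inserting these identities in (5.1), we obtain (1.4) with $e_\varepsilon=\int e(x,0)\,dx$ and

$$
A^{ij}_{\mu\nu}=M_{\mu\nu}\delta_{ij}-\partial_\nu\omega_{ji\mu}-\partial_\mu\omega_{ij\nu},\qquad V(x,\lambda)=Pe(x,\lambda)-Pe(x,0).
$$

By (5.2), $\partial_\mu V=P(\partial_i\theta_{i\mu}-h\cdot\partial_\mu U)$. The convergence of $A$, $b$ and $V$ thus follows from Proposition 4.1. Finally, $|M-I|\le3\delta/4$ and

$$
\|\partial_\lambda\omega\|_{L^\infty}\le CN^{-\alpha}\|\partial_\lambda\theta\|_{C^{\alpha-1}} .
$$

Hence $|A-I|\le\delta$ once $N$ is large. ∎

From now on we set

$$
k=4d+8,\qquad k_0=2d+5,
$$

and apply Theorem 1.2 with $m=k+10$ and $\delta\le1/10$. We call the result a *chart of radius $R$*. For each $x$, the map $U_\varepsilon(x,\cdot)$ is then a diffeomorphism onto its image, which contains the ball of radius $R-1$. Constants below may depend on the chart, but never on $\varepsilon$.

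Let $\mathcal F(v)$ denote the integral in (1.4) and $\mathcal L(x,\lambda,p)$ its integrand. Differentiating (1.4) gives

$$
\mathcal F'(v)=-\nabla\cdot\big(A(x,v)\nabla v+b(x,v)\big)+\partial_\lambda\mathcal L(x,v,\nabla v)=\partial_\lambda U(x,v)^{T}\,\mathcal E'(u).
$$

Since (1.3) reads $\mathscr Du+\mathcal E'(u)=0$, it is equivalent in the chart to

$$
M(x,v)\ddot v+\Gamma(x,v)[\dot v,\dot v]+\mathcal F'(v)=0\qquad\text{or}\qquad \Omega(x,v)\dot v+\mathcal F'(v)=0, \tag{5.3}
$$

in the wave and Schrödinger cases respectively. Here $\Gamma=\partial_\lambda U^T\partial_\lambda^2U$ and $\Omega=\partial_\lambda U^TJ\,\partial_\lambda U$. The matrix $\Omega$ is antisymmetric, and $|M-I|,|\Omega-J|\le3\delta$.

## 6 Estimates for the transformed equation

### 6.1 Linear estimates

In the Schrödinger case, the energy estimate produces a term $\langle Bz,\dot z\rangle$. Here $z\in H^1$ and $\Omega\dot z\in H^{-1}$, but $B$ and $\Omega$ are too rough to multiply these spaces. The next lemma controls this term after integration in time.

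**Lemma 6.1.** *Let $\Omega,B\in C^1([0,t];L^\infty)$ be matrix valued, with $|\Omega-J|\le1/2$ and $|\dot\Omega|+|B|+|\dot B|\le\Lambda$. For $z\in C^1([0,t];H^1)$,*

$$
\Big|\int_0^t\langle Bz,\dot z\rangle\Big|\le C_\Lambda\sum_{r\in\{0,t\}}\|z(r)\|\,\|z(r)\|_{H^1}+C_\Lambda\int_0^t\big(\|z\|_{H^1}^2+\|\Omega\dot z\|_{H^{-1}}^2\big).
$$

*Proof.* For $N=1,2,4,\dots$, let $P_N$ be the orthogonal projection on frequencies at most $N$. It commutes with $J$, so $\Omega_N=P_N\Omega P_N$ is invertible on its range, with $\|\Omega_N^{-1}\|\le2$. Set $z_N=\Omega_N^{-1}P_N\Omega z$ and $z_{1/2}=0$. Then

$$
z_N-P_Nz=\Omega_N^{-1}P_N\Omega(z-P_Nz),\qquad \Omega_N\dot z_N=P_N\Omega\dot z+P_N\dot\Omega(z-z_N).
$$

The first identity gives $\|z-z_N\|\le C\|z-P_Nz\|$. The second gives $\|\dot z_N\|\le2\|P_N\Omega\dot z\|+C\|z\|$. They also show that $z_N\to z$ and $\dot z_N\to\dot z$ in $L^2$. With $y_N=z_N-z_{N/2}$, we deduce

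$$
\sum_NN^2\|y_N\|^2\le C\|z\|_{H^1}^2,\qquad \sum_NN^{-2}\|\dot z_N\|^2\le C\big(\|\Omega\dot z\|_{H^{-1}}^2+\|z\|^2\big). \tag{6.1}
$$

Now $\langle Bz,\dot z\rangle$ is the sum over $N$ of the increments

$$
\begin{aligned}
\langle Bz_N,\dot z_N\rangle-\langle Bz_{N/2},\dot z_{N/2}\rangle={}&\langle By_N,\dot z_N\rangle-\langle B\dot z_{N/2},y_N\rangle\\&-\langle\dot Bz_{N/2},y_N\rangle+\frac{d}{dt}\langle Bz_{N/2},y_N\rangle .
\end{aligned}
$$

The first two terms are summed by the Cauchy–Schwarz inequality and (6.1). For the last two, we use $\|z_{N/2}\|\le C\|z\|$ and $\sum_N\|y_N\|\le C\|z\|_{H^1}$. ∎

Let $L(t):H^1\to H^{-1}$ be symmetric and $C^1$ in time, with

$$
\|L\|+\|\dot L\|\le\Lambda,\qquad \langle Lz,z\rangle\ge\tfrac14\|\nabla z\|^2-\Lambda\|z\|^2 . \tag{6.2}
$$

Let $M$ be symmetric with $|M-I|\le1/2$ and $|\dot M|\le\Lambda$. Let $\Omega$ and $B$ be as in Lemma 6.1, with $\Omega$ antisymmetric. We consider the equations

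$$
M\ddot z+Lz=F+G\qquad\text{and}\qquad \Omega\dot z+Bz+Lz=G. \tag{6.3}
$$

We set $[z]=\|z\|_{H^1}+\|\dot z\|$ in the wave case. In the Schrödinger case, we set $[z]=\|z\|_{H^1}$ and $F=0$.

**Proposition 6.2.** *If $z\in C^2([0,T];H^1)$ solves one of the equations (6.3), then for $t\le T$,*

$$
[z(t)]^2\le C_{\Lambda,T}\Big([z(0)]^2+\|G(0)\|_{H^{-1}}^2+\int_0^t\|F\|^2+\|\dot G\|_{H^{-1}}^2\Big).
$$

*Proof.* Let $\mathcal I(t)$ be the expression in parentheses plus $\int_0^t[z]^2$. By Grönwall's lemma, it is enough to prove $[z(t)]^2\le C\mathcal I(t)$. Note that $\|G(t)\|_{H^{-1}}^2\le C\mathcal I(t)$.

In the wave case, pairing the equation with $\dot z$ gives

$$
\frac d{dt}\Big(\tfrac12\langle M\dot z,\dot z\rangle+\tfrac12\langle Lz,z\rangle-\langle G,z\rangle\Big)=\tfrac12\langle\dot M\dot z,\dot z\rangle+\tfrac12\langle\dot Lz,z\rangle+\langle F,\dot z\rangle-\langle\dot G,z\rangle .
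$$

Also $\|z(t)\|^2\le C\mathcal I(t)$, by integrating $\dot z$. The claim follows from (6.2).

In the Schrödinger case, $\langle\Omega\dot z,\dot z\rangle=0$, so that

$$
\frac d{dt}\Big(\tfrac12\langle Lz,z\rangle-\langle G,z\rangle\Big)=\tfrac12\langle\dot Lz,z\rangle-\langle\dot G,z\rangle-\langle Bz,\dot z\rangle .
$$

The equation gives $\|\Omega\dot z\|_{H^{-1}}\le C(\|z\|_{H^1}+\|G\|_{H^{-1}})$. Lemma 6.1 and (6.2) then yield

$$
\|z(t)\|_{H^1}^2\le C\mathcal I(t)+C\|z(t)\|\,\|z(t)\|_{H^1}.
$$

Integrating $\partial_t(\Omega z)$ gives $\|\Omega z(t)\|_{H^{-1}}^2\le C\mathcal I(t)$. Hence

$$
\tfrac12\|z\|^2\le\langle\Omega z,Jz\rangle\le C\mathcal I^{1/2}\|z\|_{H^1},
$$

and we conclude by Young's inequality. ∎

### 6.2 Elliptic estimates

Let $v$ be a smooth solution of (5.3) with $|v|\le R$, and write $v_j=\partial_t^jv$. We set

$$
\mathsf N=\sum_{j\le k_0}\|v_j\|_{C^{1+\eta}},\qquad \mathsf E=\sum_{j\le k}[v_j].
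$$

Differentiating (5.3) $j$ times gives

$$
-\nabla\cdot\big(A(x,v)\nabla v_j\big)=\nabla\cdot G_j+H_j . \tag{6.4}
$$

Both $G_j$ and $H_j$ are finite sums of products. Each product consists of a $\lambda$-derivative of a coefficient, evaluated at $(x,v)$, and of factors $v_i$ or $\nabla v_i$.

- In $G_j$, the indices add up to at most $j$, and $\nabla v_j$ does not occur.
- In $H_j$, they add up to at most $j+2$, and gradient factors have index at most $j$.

We use repeatedly that a product of total index at most $k+2$ has at most one factor of index larger than $k_0$.

**Lemma 6.3.** *The following holds at any fixed time.*

1. *Let $l\le k$. Suppose that $\|v_j\|_{L^\infty}\le\Lambda$ for $j\le l+2$, and that $v$ has modulus of continuity $\varpi$. Then $\|v_j\|_{C^{1+\eta}}\le C(\Lambda,\varpi)$ for $j\le l$.*
2. *One has $\sum_{j\le k-2d}\|v_j\|_{C^{1+\eta}}\le C(\mathsf N)(1+\mathsf E)$.*

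*Proof.* For item 1, we start with $j=0$. Here $G_0=b(x,v)$ and $|H_0|\le C(1+|\nabla v|^2)$. Suppose that $\|\nabla v\|_{L^\infty}\ge1$, and set $r=\kappa/\|\nabla v\|_{L^\infty}$ with $\kappa\in(0,1)$. On a ball of radius $r$, the rescaled $C^\eta$ norms of $A(x,v)$ and $b(x,v)$ are bounded independently of $r$ and $\kappa$. The interior Schauder estimate, applied around a maximum point of $|\nabla v|$, gives

$$
\kappa=r\|\nabla v\|_{L^\infty}\le C\big(\varpi(2r)+r+\kappa^2\big).
$$

For $\kappa=1/(2C)$, this bounds $r$ from below, and hence $\nabla v$ from above. Then (2.2) bounds $v$ in $C^{1+\eta}$.

For $j\ge1$, induction and (2.2) give $\|v_j\|_{C^{1+\eta}}\le C(1+\|v_j\|_{C^1})$. We conclude by interpolating with the $L^\infty$ bound.

For item 2, all factors but one in each product are controlled by $\mathsf N$. Suppose that $v_0,\dots,v_l$ are bounded in $W^{1,p}$ by $C(\mathsf N)(1+\mathsf E)$. This holds for $l=k$ and $p=2$. Let $1/p'=1/p-1/(2d)$. For $j\le l-2$, the term $H_j$ satisfies the same bound in $L^p$, while

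$$
\|G_j\|_{L^{p'}}\le C(\mathsf N)\Big(1+\sum_{i<j}\|\nabla v_i\|_{L^{p'}}+\sum_{i\le j}\|v_i\|_{L^{p'}}\Big).
$$

By the Sobolev embedding, (2.1) and induction on $j$, the functions $v_0,\dots,v_{l-2}$ satisfy the bound in $W^{1,p'}$.

After $d-1$ steps we reach $p=2d$ and $l=k-2d+2$. Since $W^{1,2d}\subset C^\eta$, one more step, using (2.2) instead of (2.1), finishes the proof. ∎

### 6.3 Nonlinear estimates

**Proposition 6.4.** *If $\mathsf N\le\Lambda$ on $[0,T]$, then on this interval*

$$
\mathsf E+\sum_{j\le k-2d}\|v_j\|_{C^{1+\eta}}\le C_{\Lambda,T}\big(1+\mathsf E(0)\big).
$$

*Proof.* We differentiate (5.3) $k$ times and set $z=v_k$. The Hessian $L=\mathcal F''(v)$ is symmetric. It satisfies (6.2), with a constant depending on $\Lambda$, because $|A-I|\le\delta$ and $v,\dot v$ are bounded in $C^1$. The difference $Lz-\partial_t^k\mathcal F'(v)$ involves only $v_j$ and $\nabla v_j$ for $j<k$. We put it in $G$.

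In the wave case, let $F=M\ddot z-\partial_t^k(M\ddot v+\Gamma[\dot v,\dot v])$. It involves only the $v_j$ with $j\le k+1$, and no gradients.

In the Schrödinger case,

$$
\partial_t^k(\Omega\dot v)=\Omega\dot z+Bz+\dots,\qquad Bz=k\,\partial_t\big(\Omega(x,v)\big)z+\big(\partial_\lambda\Omega(x,v)[z]\big)\dot v .
$$

The omitted terms involve only indices $j<k$, and we add them to $G$. Both $B$ and $\dot B$ are bounded in terms of $\Lambda$.

In both cases $z$ solves (6.3), and

$$
\|F\|+\|G\|_{H^{-1}}+\|\dot G\|_{H^{-1}}\le C_\Lambda(1+\mathsf E).
$$

For $j<k$ we also have $[v_j(t)]\le[v_j(0)]+\int_0^t[v_{j+1}]$. Proposition 6.2 therefore gives

$$
\mathsf E(t)^2\le C\Big(1+\mathsf E(0)^2+\int_0^t\mathsf E^2\Big).
$$

We conclude by Grönwall's lemma and Lemma 6.3. ∎

All these estimates also hold backwards in time.

**Corollary 6.5.** *Suppose that $|v(t_0)|\le R-2$ and $\mathsf N(t_0)+\mathsf E(t_0)\le\Lambda$. There exist $T_0,C>0$, depending only on $\Lambda$ and the chart, such that the solution exists for $|t-t_0|\le T_0$ and satisfies*

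$$
|v|\le R-1,\qquad \sum_{j\le k_0+3}\|v_j\|_{C^{1+\eta}}\le C .
$$

*Proof.* Note that $k-2d=k_0+3$. As long as $|t-t_0|\le1$, $|v|\le R-1$ and $\mathsf N\le\Lambda+1$, Proposition 6.4 gives the second bound. Then $v$ and $\mathsf N$ change by at most $C|t-t_0|$. A continuity argument concludes, since a bounded solution of (1.3) can be continued. ∎

**Proposition 6.6.** *Let $v,\tilde v\in C^2([0,T];C^1)$ have norms at most $\Lambda$ and satisfy $|v|,|\tilde v|\le R$. Suppose that they solve (5.3) for two sets of coefficients with the bounds of a chart. Let $\mathsf d$ be the uniform distance between these coefficients and between their first three $\lambda$-derivatives. Then*

$$
\sup_{t\le T}\,[\tilde v(t)-v(t)]\le C_{\Lambda,T}\big([\tilde v(0)-v(0)]+\mathsf d\big).
$$

*Proof.* Let $z=\tilde v-v$, and mark the second set of coefficients with a tilde. The operator $L=\int_0^1\tilde{\mathcal F}''(v+rz)\,dr$ is symmetric, satisfies (6.2), and

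$$
Lz=\tilde{\mathcal F}'(\tilde v)-\tilde{\mathcal F}'(v).
$$

We subtract the two equations and put $\mathcal F'(v)-\tilde{\mathcal F}'(v)$ in $G$.

In the wave case, this gives (6.3) with the matrix $\tilde M(x,\tilde v)$ and $\|F\|\le C([z]+\mathsf d)$. In the Schrödinger case, it gives (6.3) with the matrix $\tilde\Omega(x,\tilde v)$ and

$$
Bz=\int_0^1\big(\partial_\lambda\tilde\Omega(x,v+rz)[z]\big)\dot v\,dr,
$$

after adding $(\Omega-\tilde\Omega)(x,v)\dot v$ to $G$.

In both cases $\|G\|_{H^{-1}}+\|\dot G\|_{H^{-1}}\le C\mathsf d$. Proposition 6.2 and Grönwall's lemma give the result. ∎

## 7 A fixed point argument for the initial data

*Proof of Theorem 1.1, item 1.* It suffices to approximate smooth data $(\phi_0,\phi_1)$, where $\phi_1=0$ by convention in the Schrödinger case. We take a chart of radius $R=\|\phi_0\|_{L^\infty}+3$, with $\delta$ small. Set $(q,J_q)=(2,I)$ in the wave case and $(q,J_q)=(1,J)$ in the Schrödinger case.

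For a small $\varrho>0$, we substitute

$$
v(t,x)=\phi_0(x)+t\phi_1(x)+\varrho\,\zeta(r,y),\qquad r=t/\varrho^{2/q},\quad y=x/\varrho,
$$

in (5.3), and multiply the equation by $\varrho$. The unknowns are the derivatives $\zeta_j=\partial_r^j\zeta(0,\cdot)$ for $j\le k+2$. Let $\mathscr G_j(\zeta)$ be the $j$-th $r$-derivative at $r=0$ of the left hand side, for $j\le k+2-q$. This defines a map

$$
\mathscr G:(C^{1+\eta})^{k+3}\to(C^{\eta-1})^{k+3-q}
$$

on the unit ball, where the norms are taken in the variable $y\in\varrho^{-1}\mathbf T^d$.

All $r$-derivatives of $v$ are $O(\varrho)$, and the terms $\Gamma$ and $\partial_\lambda\mathcal L$ come with a factor $\varrho$. In the wave case, it follows that

$$
\mathscr G_j(\zeta)=M\zeta_{j+2}-\nabla_y\cdot(A\nabla_y\zeta_j)-\mathbf 1_{j=0}\,\nabla_y\cdot(A\nabla\phi_0+b)+O(\varrho).
$$

The coefficients are evaluated at $(x,\phi_0(x))$, and the error is $O(\varrho)$ together with its derivative in $\zeta$. In the Schrödinger case, the first term is $\Omega\zeta_{j+1}$.

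A $C^\eta$ function of $x$ has a seminorm $O(\varrho^\eta)$ in the variable $y$. Setting $(\mathscr G^0\zeta)_j=J_q\zeta_{j+q}-\Delta_y\zeta_j$, we thus obtain on the unit ball

$$
\|\mathscr G(0)\|\le C\varrho^\eta,\qquad \|D\mathscr G(\zeta)-\mathscr G^0\|\le C_0\delta+C\varrho^\eta, \tag{7.1}
$$

where $C_0$ does not depend on the chart.

The operator $\mathscr G^0$ has a right inverse $\mathscr H$, which we build as a sum of two parts. Let $P$ be a smooth Fourier cut-off at unit scale in $y$.

- For the low frequencies, set $\zeta_j=0$ for $j<q$, and solve upwards by $\zeta_{j+q}=J_q^{-1}(Pf_j+\Delta_y\zeta_j)$.
- For the high frequencies, set $\zeta_j=0$ for $j>k+2-q$, and solve downwards by $\zeta_j=(-\Delta_y)^{-1}\big((1-P)f_j-J_q\zeta_{j+q}\big)$.

The norm of $\mathscr H$ is bounded independently of $\varrho$ and of the chart. We choose $\delta$ with $C_0\delta\|\mathscr H\|\le1/4$, and then $\varrho$ small. By (7.1), the map $f\mapsto f-\mathscr G(\mathscr Hf)$ is a contraction on the ball of radius $1/\|\mathscr H\|$, uniformly in $\varepsilon$. Its fixed point gives $\zeta^\varepsilon=\mathscr Hf=O(\varrho^\eta)$ with $\mathscr G(\zeta^\varepsilon)=0$. As the coefficients converge in $C^\eta$, the $\zeta^\varepsilon$ converge in $C^{1+\eta}$.

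For fixed $\varepsilon$, the last $q$ components of $\zeta^\varepsilon$ are trigonometric polynomials. The other components solve the elliptic system (6.4) with smooth coefficients, so they are smooth by bootstrapping.

Consider the smooth solution of (5.3) with $v(0)=\phi_0+\varrho\zeta_0^\varepsilon(\cdot/\varrho)$ and, in the wave case, $\dot v(0)=\phi_1+\zeta_1^\varepsilon(\cdot/\varrho)$. The equations $\mathscr G_j=0$ are exactly those which determine its time derivatives at $t=0$, up to order $k+2=4d+10$. These derivatives therefore converge uniformly, and so do those of $u^\varepsilon=U_\varepsilon(x,v)$. Hence the data of $u^\varepsilon$ are prepared. Their limit lies within $C\delta(1+\|\phi_1\|_{L^\infty})+C\varrho^\eta$ of $(\phi_0,\phi_1)$, which can be made arbitrarily small. ∎

## 8 Convergence of the renormalised solutions

*Proof of Theorem 1.1, items 2 to 4.* Take prepared data and a chart of radius $R\ge\sup_\varepsilon\|u^\varepsilon(0)\|_{L^\infty}+3$. Write $u^\varepsilon=U_\varepsilon(x,v^\varepsilon)$. Since $\partial_\lambda U_\varepsilon$ is uniformly invertible, uniform bounds on the time derivatives of $u^\varepsilon$ imply the same bounds for $v^\varepsilon$. Moreover,

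$$
|v^\varepsilon(x)-v^\varepsilon(x')|\le2|u^\varepsilon(x)-u^\varepsilon(x')|+C|x-x'|^\eta . \tag{8.1}
$$

The functions $u^\varepsilon(0)$ converge uniformly, so the $v^\varepsilon(0)$ are equicontinuous. By Lemma 6.3, $\mathsf N(0)+\mathsf E(0)$ is bounded uniformly in $\varepsilon$. The data of $v^\varepsilon$ converge uniformly and are bounded in $C^{1+\eta}$, so they converge for $[\,\cdot\,]$.

Corollary 6.5 gives an interval $I=[-T_0,T_0]$ on which $v^\varepsilon$ is bounded in $C^{k_0+3}(I;C^{1+\eta})$. By Proposition 6.6, it is Cauchy in $C(I;H^1)$. By compactness it converges in $C^{k_0+2}(I;C^1)$, to a solution of (5.3) with the limiting coefficients. Hence $u^\varepsilon$ converges in $C^{k_0+2}(I;C^\eta)$, and $k_0+2=2d+7$. Letting $(T_-,T_+)$ be the maximal interval with this property on compact subintervals, we obtain item 2.

For item 3, suppose that $T_+<\infty$ and that $\sum_{j\le k_0+2}\|\partial_t^ju\|_{C^\eta}\le R_0$ on $[0,T_+)$. Take a chart of radius $R_0+4$, and fix $T<T_+$. For small $\varepsilon$, the same sum for $u^\varepsilon$ is at most $R_0+1$ on $[0,T]$.

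By (8.1) and Lemma 6.3, $\mathsf N$ is bounded on $[0,T]$ by a constant independent of $T$ and $\varepsilon$. As the data are prepared, $\mathsf E(0)$ is bounded in the new chart too, and Proposition 6.4 then bounds $\mathsf E$ on $[0,T]$. Corollary 6.5 extends these bounds to $[0,T+T_0]$, with $T_0$ independent of $T$. The previous argument gives convergence on that interval. For $T$ close to $T_+$, this contradicts maximality. The time $T_-$ is treated in the same way.

For item 4, consider two prepared families with the same limit and the same model $Z$. Build their charts with the same parameters $s$ and $N$, so that the limiting coefficients agree. On any common compact interval of existence, the two limits solve the same equation (5.3) with the same data. They coincide by Proposition 6.6, and their maximal intervals then coincide by item 3. ∎

## 9 Global weak solutions

We work under the assumptions of Theorem 1.3, and take $R=\infty$ in Proposition 4.1. Set

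$$
a=(\partial_\lambda U)^2,\qquad V(x,\lambda)=-\int_0^\lambda(h\,\partial_\lambda U)(x,\lambda')\,d\lambda' .
$$

We have $1/2\le a\le2$. The functions $a$ and $\partial_\lambda V$, with their first few $\lambda$-derivatives, are bounded and converge in $C^\eta$, uniformly in $\lambda\in\mathbf R$.

For $n=1$ one has $\int\theta_i(x,v)\partial_iv\,dx=-\int\int_0^{v}\partial_i\theta_i\,d\lambda\,dx$. By (5.1) and (5.2), we may therefore take

$$
\mathcal F(v)=\int\tfrac12a(x,v)|\nabla v|^2+V(x,v)\,dx,\qquad E(v)=\mathcal F(v)+\int\tfrac12a(x,v)\dot v^2\,dx .
$$

Write $\mathcal Q(f,g)=\dot f\dot g-\nabla f\cdot\nabla g$ and $a_\lambda=\partial_\lambda a$. A *weak solution* of (1.5) is a function $v$ such that $(v,\dot v)$ is weakly continuous in $H^1\times L^2$ and

$$
\iint a\,\mathcal Q(v,\psi)+\tfrac12a_\lambda\mathcal Q(v,v)\psi-\partial_\lambda V\,\psi=0 \tag{9.1}
$$

for all bounded $\psi\in H^1(\mathbf R\times\mathbf T^d)$ with compact support.

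*Proof of Theorem 1.3.* **Compactness.** For fixed $\varepsilon$, the nonlinearity in (1.3) is globally Lipschitz. Hence $u^\varepsilon$ is global and conserves its energy. Testing its equation against $\partial_\lambda U_\varepsilon(x,v^\varepsilon)\psi$ shows that $v^\varepsilon$ satisfies (9.1) with the coefficients $a_\varepsilon,V_\varepsilon$.

Since $|V_\varepsilon|\le C|\lambda|$, conservation of energy bounds $(v^\varepsilon,\dot v^\varepsilon)$ in $H^1\times L^2$ on compact time intervals. The equation bounds $\partial_t(a_\varepsilon\dot v^\varepsilon)$ in $H^{-1}+L^1$. Along a subsequence, $v^\varepsilon\to v$ in $C_{\rm loc}(\mathbf R;L^2)$ and almost everywhere, and $(v^\varepsilon,\dot v^\varepsilon)$ converges weakly at each time. Lower semicontinuity gives $E(v(t))\le E(v(0))$.

**Passage to the limit.** Only the quadratic term in (9.1) needs an argument. Let $\varphi$ be a test function supported in $|x-x_0|\le r$, and set

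$$
\beta(\lambda,\lambda')=\big(a(x_0,\lambda')/a(x_0,\lambda)\big)^{1/2}-1 .
$$

We take $\psi=\varphi\,\beta(v^\varepsilon,v)$ in the equation for $v^\varepsilon$. As $\beta(v^\varepsilon,v)$ is bounded and tends to zero almost everywhere, we obtain

$$
\iint\varphi\,\big(a\,\partial_\lambda\beta+\tfrac12a_\lambda\beta\big)\mathcal Q(v^\varepsilon,v^\varepsilon)\ \longrightarrow\ -\iint\varphi\,a\,\partial_{\lambda'}\beta(v,v)\,\mathcal Q(v,v).
$$

On the left, $a$ is evaluated at $(x,v^\varepsilon)$ and $\beta$ at $(v^\varepsilon,v)$. At $x=x_0$, the choice of $\beta$ gives

$$
a\,\partial_\lambda\beta+\tfrac12a_\lambda\beta=-\tfrac12a_\lambda,\qquad a\,\partial_{\lambda'}\beta(\lambda,\lambda)=\tfrac12a_\lambda .
$$

On the support of $\varphi$, these identities hold up to $O(r^\eta)$. It follows that

$$
\Big|\iint\varphi\,\big(a_\lambda(x,v^\varepsilon)\mathcal Q(v^\varepsilon,v^\varepsilon)-a_\lambda(x,v)\mathcal Q(v,v)\big)\Big|\le Cr^\eta\iint|\varphi|\big(|\nabla_{t,x}v^\varepsilon|^2+|\nabla_{t,x}v|^2\big)+o(1).
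$$

We decompose a general test function with a partition of unity at scale $r$, sum, and let $\varepsilon\to0$ and then $r\to0$. The quadratic term converges in the sense of distributions. This gives (9.1) for smooth $\psi$, and then for all admissible $\psi$ by mollification. Item 1 follows.

**Weak-strong uniqueness.** Let $v$ now be the solution of Theorem 1.1, written in this chart. By Lemma 6.3, it is $C^3$ in time with values in $C^1$. Let $\tilde v$ be a weak solution with the same data and $E(\tilde v(t))\le E(\tilde v(0))$. Write $z=\tilde v-v$, $a=a(x,v)$ and $\tilde a=a(x,\tilde v)$, and define

$$
\mathcal H=\int\tfrac12\tilde a\,\dot z^2+\mathcal F(\tilde v)-\mathcal F(v)-\mathcal F'(v)[z].
$$

The integrand of $\mathcal F$ is quadratic in the gradient, its first and second $\lambda$-derivatives have bounded coefficients, and $\nabla v$ is bounded. Taylor's formula therefore gives $\mathcal H\ge\frac18(\|\dot z\|^2+\|\nabla z\|^2)-C\|z\|^2$. Expanding the square,

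$$
\mathcal H-E(\tilde v)=-\int\tilde a\,\dot{\tilde v}\,\dot v+\int\tfrac12\tilde a\,\dot v^2-\mathcal F(v)-\mathcal F'(v)[z].
$$

We differentiate the first term using (9.1) for $\tilde v$, tested against $\dot v$. For the last term we use $\mathcal F'(v)=-(a\ddot v+\frac12a_\lambda\dot v^2)$. The result is

$$
\begin{aligned}
\frac d{dt}\big(\mathcal H-E(\tilde v)\big)={}&\big(\mathcal F'(\tilde v)-\mathcal F'(v)-\mathcal F''(v)z\big)[\dot v]\\&+\int\dot z\Big((a-\tilde a)\ddot v+\tfrac12(a_\lambda-\tilde a_\lambda)\dot v^2-\tfrac12\tilde a_\lambda\dot v\,\dot z\Big).
\end{aligned}
$$

Since $\dot v\in C^1$, Taylor's formula bounds the first line by $C\|z\|_{H^1}^2$. The second line is at most $C(\|z\|^2+\|\dot z\|^2)$. Using $\mathcal H(0)=0$, the energy inequality and $\|z(t)\|\le\int_0^t\|\dot z\|$, we obtain $[z(t)]^2\le C\int_0^t[z]^2$. Hence $z=0$ for positive times, and negative times are treated in the same way. ∎

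## A Symbolic index

| Symbol | Meaning | Section |
|---|---|---|
| $\alpha,\ \eta$ | Noise in $C^{\alpha-2}$, and $\eta=\alpha/2$ | 1 |
| $\mathcal W_\varepsilon,\ \mathcal E_\varepsilon$ | Renormalised potential and energy | 1 |
| $c_\varepsilon,\ Z^\varepsilon$ | BPHZ character and model | 2.2 |
| $\Psi^\varepsilon$ | Renormalised parabolic solution map | 2.3 |
| $U,\ h,\ \theta$ | Stochastic data | 4 |
| $A,\ b,\ V,\ \mathcal F$ | Transformed energy | 5 |
| $M,\ \Gamma,\ \Omega$ | Coefficients of the time derivatives | 5 |
| $k,\ k_0$ | $4d+8$ and $2d+5$ | 5 |
| $[z],\ \mathsf N,\ \mathsf E$ | Energy norm, low norm and high norm | 6 |
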